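\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\ii}{{\rm i}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\sM}{\mathsf M}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent\textsc{Proof}: }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1}}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{rem}[pro]{Remark}
\newtheorem{df}[pro]{Definition}
\numberwithin{equation}{section}

\title{\Large\bf Almost periodic vibrations of\\
completely resonant wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

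\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $f(u)=a_3u^3+O(u^5)$ be odd and analytic, with $a_3\ne0$. We show that
$u_{tt}-u_{xx}+f(u)=0$, with Dirichlet conditions, has small analytic
solutions which are almost periodic in time and have infinitely many
rationally independent frequencies. They fill linearly stable invariant tori
of infinite dimension. The equation has no mass term and no external
parameter. Starting from a periodic solution, we excite one mode at a time.
The twist and non-resonance conditions needed at each step are recovered from
the equation by high frequency asymptotics.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the recurrent motions of the nonlinear string
\begin{equation}\label{eq}
u_{tt}-u_{xx}+f(u)=0,\qquad u(t,0)=u(t,\pi)=0,
\end{equation}
where $f$ is odd and real analytic near $0$. Our main case is
\begin{equation}\label{cubic}
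f(u)=a_3u^3+O(u^5),\qquad a_3\neq0 .
\end{equation}
The linear frequencies are then the integers, so every solution of the
linearized problem has period $2\pi$: the equation is {\sl completely
resonant}. We ask whether the nonlinearity alone can produce solutions with
{\sl infinitely many} independent frequencies.

Most of the literature on completely resonant strings concerns periodic
solutions. Forced vibrations were found by Rabinowitz [R67] for monotone
nonlinearities, and by Berti and Biasco [BBi06] for a class of non-monotone
ones. The issue in these papers is to decide which linear waves survive, and
this leads to a bifurcation equation of infinite dimension. For the free
vibrations of \eqref{eq}-\eqref{cubic} that equation is solved by an elliptic
function. Periodic solutions branching from it were obtained in [LS88], [BP01]
for null sets of frequencies, and in [GMP05], [BBo06] for sets of positive
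measure. Quasi-periodic solutions were constructed in [Pr05], [Y06] under
periodic boundary conditions, which allow travelling waves and solutions
independent of $x$. The KAM theory of [K87], [W90], [P96] uses a potential or
a mass to remove the resonances.

Almost periodic solutions of wave equations were constructed by Bourgain
[Bo96], see also [CY21], with the help of infinitely many external parameters.
The first infinite dimensional tori for a fixed non-integrable Hamiltonian PDE
are due to Bernier, Gr\'ebert and Robert [BGR24], who treated the
Schr\"odinger equation on the circle. Their work was followed by [BPr26],
where the tori are Lagrangian, and by [WY26], [H26] on equations of modified
KdV and Benjamin-Ono type.

For the Schr\"odinger equation the quartic Birkhoff normal form is a function
of the actions, and it tells how the amplitudes move the frequencies. For
\eqref{eq}-\eqref{cubic} there is no dispersion, and the normal form couples
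all quadruples of modes with $j_1+j_2+j_3+j_4=0$. So there is no family of
linear tori to be continued. In this paper we construct infinite dimensional
tori for this equation, to our knowledge for the first time, and we prove
that they are linearly stable.

\subsection{Main Results}

Let $\cE:=H^1_0(0,\pi)\times L^2(0,\pi)$ be the space of the pairs $(u,u_t)$.

\begin{df}\label{df:torus}
A {\sl stable infinite dimensional torus} of \eqref{eq} is the image of a
continuous injective map $z:\T^S\to\cE$, with $S\subset\N$ infinite, for which
there are rationally independent numbers $\om=(\om_a)_{a\in S}$ such that, for
every $\theta\in\T^S$:
\begin{itemize}
\item[(i)] $(u,u_t)=z(\theta+\om t)$ solves \eqref{eq}, and $u$ is real
analytic in $(t,x)$;
\item[(ii)] the flow of the equation linearized at this solution is
\begin{equation}\label{floq}
G(\theta+\om t)\,e^{\ii t\Om}\,\big(1+t\cN(\theta)\big)\,G(\theta)^{-1}.
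\end{equation}
Here $G,G^{-1},\cN:\T^S\to\mathcal L(\cE)$ are continuous, $\cN^2=0$, and
$e^{\ii t\Om}$ is a group of isometries which rotates each Fourier mode of the
string at a constant speed $\Om_j$.
\end{itemize}
\end{df}

The solutions in (i) are almost periodic. They are not quasi-periodic, because
their frequency module has infinite rank. By (ii) the linearized flow has norm
$O(1+|t|)$. The factor $1+t\cN$ is the usual shear along the torus.

\medskip\noindent
{\bf Theorem 1} {\it Let $f$ be odd, real analytic and satisfy \eqref{cubic}.
There is a set $\mathcal C\subset\{\om\in\R:\ a_3(\om-1)>0\}$, of one-sided
density one at $\om=1$, with the following property. For $\om\in\mathcal C$,
problem \eqref{eq} has a $2\pi/\om$-periodic solution
$$
u_\om(t,x)=\sqrt{2(\om-1)/a_3}\;\big(\eta(\om t+x)-\eta(\om t-x)+o(1)\big)
\qquad(\om\to1),
$$
where $\eta$ is the elliptic function of subsection \ref{ss:res}, and for every
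$\delta>0$ there is a continuum of stable infinite dimensional tori within
Hausdorff distance $\delta$ of the orbit of $u_\om$ in $\cE$.

In particular $u_{tt}-u_{xx}\pm u^3=0$ has arbitrarily small, analytic,
linearly stable, almost periodic solutions which are not quasi-periodic.}

\medskip
We deduce Theorem 1 from a result which requires neither \eqref{cubic} nor
small amplitude. It concerns {\sl KAM families}, that is, families of finite
dimensional elliptic tori with a non-degenerate normal form (Definition
\ref{df:fam}). In section \ref{s:asy} we attach four numbers to each such
torus. They describe its normal frequencies $\Om_j$ and its reduced twist
matrix $B$ at infinity:
\begin{equation}\label{four}
\Om_j=j+\frac{m_1}{j}+\frac{m_3}{j^3}+O(j^{-4}),\qquad
\lim_{i,j,|i-j|\to\infty}B_{ij}=b_\infty,\qquad
\lim_{j\to\infty}B_{jj}=b_\infty-b_0 .
\end{equation}
We call a KAM family {\sl admissible} if all its tori satisfy
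\begin{equation}\label{adm}
m_1m_3<0,\qquad b_0b_\infty<0 .
\end{equation}

\noindent
{\bf Theorem 2} {\it Let $f$ be odd and real analytic. For almost every torus
of an admissible KAM family and every $\delta>0$, there is a continuum of
stable infinite dimensional tori within Hausdorff distance $\delta$ of it.}

\begin{rem}
In {\rm [BGR24]} the approximating tori are linearly stable, but this property
is not carried to the limit. Here it is kept, because the differentials of the
changes of variables converge in operator norm.
\end{rem}

\begin{rem}
The set $S$ of excited modes is chosen during the proof, and the amplitudes
decrease very fast. We do not obtain tori with $S=\N$, and we make no claim
that almost periodic solutions are typical.
\end{rem}

\subsection{Scheme of the Proof}

We build tori of dimension $1,2,3,\dots$, each very close to the previous one.
This scheme is due to P\"oschel [P02]. Its version without external parameters
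is due to [BGR24], as are the devices of normalizing part of the fourth order
jet in the KAM theorem and of preparing each excitation by a Birkhoff normal
form. Our norm is a majorant norm in the spirit of [BBP13].

To excite a mode $n$ on a torus with frequencies $\om$ we need $B_{nn}\neq0$,
and we must control the divisors
\begin{equation}\label{divs}
\om\cdot\ell+k\Om_n+\Om_i+\Om_j
\end{equation}
for all $k$. Neither $\Om$ nor $B$ is known explicitly, even at the first
step. Moreover, since $\Om_j-j\to0$, every splitting $kn=|i|+|j|$ is a
candidate for a resonance. We deal with this in three steps.

First, we prove \eqref{four} {\sl a posteriori}, for every torus of a KAM
family, by inserting its normal form in the equation (section \ref{s:asy}).
So no asymptotic expansion has to be carried through the KAM iteration of
section \ref{s:kam}.

Second, under \eqref{adm} we show that a degenerate divisor \eqref{divs}
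forces $n\kappa$ to be close to an integer, where $\kappa$ belongs to a finite
set of irrational numbers. Hence all $n$ outside a set of density zero can be
excited. The excitation hardly changes $m_1,m_3,b_0$, and it changes
$b_0/b_\infty$ into approximately $b_0/b_\infty-1$. Thus \eqref{adm}
reproduces itself (section \ref{s:two}).

Third, we start the induction from the periodic orbit of the averaged system
used in [LS88], [BP01]. We prove that it is elliptic, and we compute the four
numbers (section \ref{s:one}).

\medskip\noindent
{\bf Notations:} $\N:=\{1,2,\dots\}$, $\Z_*:=\Z\setminus\{0\}$,
$\T:=\R/2\pi\Z$. For $\ell\in\Z^d$, $|\ell|$ is the Euclidean norm and
$[\ell]:=1+|\ell|$. We write $\av{\cdot}$ for the mean over all angular
variables, $x\in\T$ included, and $\av{\cdot}_x$ for the mean in $x$ only.
$X$ and $X_1$ are the spaces of sequences $(z_j)_{j\in\Z_*}$ with norms
$\sum|z_j|$ and $\sum|j||z_j|$. For a function of a parameter,
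$|\cdot|_{\rm Lip}$ is the sup norm plus the Lipschitz constant.

\section{Preliminaries}

Extend $u$ to an odd function of $x\in\T$. Put
$e_j:=e^{\ii jx}-e^{-\ii jx}$ and write
$$
u=\sum_{j\in\Z_*}z_je_j,\qquad u_t=\sum_{j\in\Z_*}\ii jz_je_j,\qquad
z_{-j}=\bar z_j .
$$
The norm of $\cE$ becomes $(\sum j^2|z_j|^2)^{1/2}$, so that
$X_1\subset\cE\subset X$. Equation \eqref{eq} becomes
\begin{equation}\label{ham}
\dot z_j=\ii jz_j+\frac{\ii}{4j}\av{f(u)e_{-j}}_x
=\frac{\ii}{j}\,\partial_{z_{-j}}H,\qquad
H:=H_2+\frac14\Big\langle\int_0^uf\Big\rangle_x ,
\end{equation}
with $H_2:=\sum_{j>0}j^2z_jz_{-j}$. Its Cauchy problem is locally well posed
in the ball of $X$ on which the power series of $f(u)$ converges. Identities
which involve unbounded quadratic Hamiltonians are understood on $X_1$.
Additive constants in Hamiltonians are dropped.

\subsection{A class of Hamiltonians}

Let $S\subset\N$ have $d<\infty$ elements. Call $j\in\Z_*$ {\sl normal} if
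$|j|\notin S$. We use the variables $\theta\in\T^S$, $y\in\R^S$ and
$w=(w_j)_{j\ {\rm normal}}$, which we regard as an element of $X$. The actions
are $I_a:=y_a$ for $a\in S$ and $I_j:=jw_jw_{-j}$ for normal $j>0$. The
derivative of $F$ along the flow of $K$ is
$$
{\rm ad}_KF=\{K,F\}:=\partial_yK\cdot\partial_\theta F
-\partial_\theta K\cdot\partial_yF
+\sum_j\frac{\ii}{j}\,\partial_{w_{-j}}K\,\partial_{w_j}F .
$$
Consider series
$F=\sum F_{\ell,\alpha,j_1\dots j_q}e^{\ii\ell\cdot\theta}y^\alpha
w_{j_1}\cdots w_{j_q}$ with coefficients symmetric in $j_1,\dots,j_q$, and set
\begin{equation}\label{norm}
\|F\|_{s,r}:=\sum_{\ell,\alpha,q}e^{s\sum_a a|\ell_a|}\,r^{2|\alpha|+q}
\sup_{j_2,\dots,j_q}\sum_{j_1}|F_{\ell,\alpha,j_1\dots j_q}| ,
\end{equation}
where $|\alpha|=\sum\alpha_a$. If $F$ depends on a parameter, we take the
supremum of this norm and add the Lipschitz constant. A series of finite norm
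is holomorphic on
$$
D_{s,r}:=\{|{\rm Im}\,\theta_a|<as,\ |y_a|<r^2,\ \|w\|_X<r\}.
$$
All our Hamiltonians are real and {\sl even}: they contain only monomials with
$q+\sum\ell_a$ even. Both properties are preserved by all the operations below.

\begin{lem}\label{l:norm}
The norm \eqref{norm} is submultiplicative. Let $0<\sigma<\min(s,1)$,
$(s',r'):=(s-\sigma,re^{-\sigma})$ and $\epsilon:=(r\sigma)^{-2}\|F\|_{s,r}$.
Then
$$
\|{\rm ad}_F^kK\|_{s',r'}\le k!\,(C\epsilon)^k\|K\|_{s,r}\qquad(k\ge1).
$$
For small $\epsilon$ the time one map $\Phi_F$ sends $D_{s',r'}$ into
$D_{s,r}$, and $\Phi_F-{\rm id}$ is bounded by $C(1+r^2)\epsilon$ in
$\mathbb C^{2d}\times X_1$.
\end{lem}
\pf See the Appendix.\qed

The {\sl order} of a monomial is $2|\alpha|+q$, and $F_k$ is the part of $F$ of
order $k$. Its {\sl charge} $\mu=(\mu_j)_{j>0}$ is given by
$\mu_j:=\deg_{w_j}-\deg_{w_{-j}}$, and $|\mu|:=\sum|\mu_j|$. In a bracket the
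pairs $(\ell,\mu)$ add up, and the orders add up and decrease by $2$. If
$$
N=\om\cdot y+\sum_{j>0\ {\rm normal}}\Om_jI_j,
$$
then ${\rm ad}_N$ multiplies the monomial by
$\ii(\om\cdot\ell+\mu\cdot\Om)$. We put $\Om_{-j}:=-\Om_j$ and
$\delta_j:=\Om_j-j$.

A monomial is {\sl integrable} if $(\ell,\mu)=0$. It is {\sl removable} if it
is not integrable, has order at most $4$, and $|\mu|\le2$. A Hamiltonian
without removable monomials is in {\sl normal form}. It can then be written as
$N+P$, where $P$ has order at least $3$ and:
\begin{itemize}
\item $P_3$ contains only monomials with $|\mu|=3$, which do not involve $y$;
\item $P_4=\frac12\sum_{i,j\in\N}A_{ij}I_iI_j$ plus monomials with $|\mu|=4$,
with $A$ symmetric.
\end{itemize}
If $P$ has finite norm then $|A_{ij}|\le C/(ij)$. When the block $A_{SS}$ is
invertible we define, for normal $i,j>0$, the bounded quantities
\begin{equation}\label{B}
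y^{(i)}:=-i\,A_{SS}^{-1}A_{Si},\qquad
B_{ij}:=ij\,\big(A_{ij}-A_{iS}A_{SS}^{-1}A_{Sj}\big).
\end{equation}
The matrix $B$ measures the twist of the normal modes at fixed $\om$.

\subsection{KAM families}

Let $\Lambda$ be the set of the numbers
$$
p,\qquad p+\Om_i,\qquad \Om_i+\Om_j\qquad(p\in\Z,\ i,j\ \mbox{normal}).
$$
If $\delta_j\to0$ this set is closed, because it accumulates only at integers.
Our non-resonance conditions are
\begin{equation}\label{mel}
|\om\cdot\ell+\lambda|\ge\gamma|\ell|^{-\tau}\quad(\ell\ne0,\ \lambda\in\Lambda),
\qquad\quad|\Om_i+\Om_j|\ge\gamma\quad(i+j\neq0).
\end{equation}

A {\sl chart} is a real holomorphic symplectic map $\Psi:D_{s,r}\to X$ with the
following properties: $\Psi-w$ is bounded in $X_1$; $2\sup\|\Psi\|_X$ is less
than the radius of convergence of $f$; on the real torus $\{y=w=0\}$, $\Psi$ is
injective and has invertible differential.

\begin{df}\label{df:fam}
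A {\sl KAM family} consists of a finite set $S\ne\emptyset$, a compact set
$\Pi\subset\R^S$ of positive measure, and charts $\Psi_\om$, $\om\in\Pi$, on a
common domain $D_{s,r}$ and continuous in $\om$ for the uniform $X_1$ distance,
such that:
\begin{itemize}
\item[(a)] $H\circ\Psi_\om=N+P$ is in normal form, with tangential frequency
$\om$;
\item[(b)] $\|P\|_{s,r}<\infty$ and $|\delta_j|_{\rm Lip}\le L/|j|$ for some
$L$;
\item[(c)] \eqref{mel} holds on $\Pi$ for some $\gamma,\tau>0$, and $A_{SS}$ is
invertible.
\end{itemize}
\end{df}

After discarding a null set, we always assume that every non-empty relatively
open subset of $\Pi$ has positive measure.

Let $z$ be a continuous map on a torus such that all the curves
$z(\theta+\om t)$ are solutions, with $\om$ rationally independent. If
$z(\theta)=z(\theta')$, then uniqueness for the Cauchy problem and density of
the orbits give $z(\cdot+\theta-\theta')=z$. Therefore
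\begin{equation}\label{inj}
z\mbox{ is injective}\iff
\mbox{its Fourier spectrum generates the group of characters.}
\end{equation}

\begin{lem}\label{l:meas}
Let $L,T\ge1$ and $\kappa\ge1/L$. Let $\psi$ and $\delta_j$ (with $j$ in a
subset of $\Z_*$) be real functions on a compact subset of $\R$ of diameter at
most $L$, with $|\delta_j|\le L/|j|$. Suppose that the difference quotients of
all the functions $\phi=\psi+\delta_{j_1}+\dots+\delta_{j_k}$, $0\le k\le q$,
have modulus in $[\kappa,4\kappa]$. Then the set where
${\rm dist}(\phi,T\Z)<t$ for some such $\phi$ has measure at most
$C(q,L)\,t^{1/(q+1)!}$.
\end{lem}
\pf See the Appendix.\qed

The same bound holds on a compact set $\Pi\subset\R^d$ of diameter at most $L$
if
\begin{equation}\label{lines}
\psi=\ell\cdot\zeta,\qquad{\rm Lip}(\zeta-{\rm id})\le\tfrac14,\qquad
|\delta_j|_{\rm Lip}\le L/|j|,\qquad|\ell|\ge4qL .
\end{equation}
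Indeed, the Lemma applies with $\kappa=|\ell|/2$ on each line parallel to
$\ell$. Hence almost every frequency $\om$ of a KAM family is {\sl generic}, by
which we mean:
\begin{itemize}
\item[(G1)] for every $q$ there is $\tau_q=\tau_q(d)$ such that, for all but
finitely many $\ell$, we have
${\rm dist}(\om\cdot\ell+\delta_{j_1}+\dots+\delta_{j_k},\Z)\ge|\ell|^{-\tau_q}$
for all $k\le q$ and all $j_1,\dots,j_k$;
\item[(G2)] if $\om\cdot\ell+\delta_{j_1}+\dots+\delta_{j_k}\in\Z$, with $k$
arbitrary, then $|\ell|\le L(|j_1|^{-1}+\dots+|j_k|^{-1})$.
\end{itemize}
(G1) follows from the Borel-Cantelli lemma. For (G2), if the inequality fails
then the function is strictly monotone in the direction $\ell$, so it takes
integer values only on a null set.

\section{A KAM theorem}\label{s:kam}

\begin{pro}\label{p:kam}
Let $S$, $0<s'<s$ and $L\ge1$ be given, and put $\tau:=6(d+1)$. There are an
integer $M_0=M_0(d)\geq 1$ and constants $C,\gamma_0>0$, depending on
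$S,s,s',L$, with the following property. Let $0<\gamma\le\gamma_0$,
$\gamma\le r\le1$ and $0<|\e|\le1$. For $\xi$ in a compact set
$\Pi\subset\R^S$ of diameter at most $L$, let
$$
K=N+\e(P+E),\qquad N=\sum_{j\in\N}(j+\e\zeta_j)I_j,\qquad
\zeta_a=\xi_a\ \ (a\in S),
$$
where $P$ is in normal form and of order at least $3$. Assume that
$$
|\zeta_j|_{\rm Lip}\le L/j\ \ (j\notin S),\qquad
\|P\|_{s,r}\le\gamma^{-1},\qquad\|E\|_{s,r}\le\gamma^{M_0},
$$
and that on $\Pi$ the frequencies of $N$ satisfy
\begin{equation}\label{low}
|\om\cdot\ell+\lambda|\ge2|\e|\gamma\quad(0<|\ell|\le16L,\ \lambda\in\Lambda),
\qquad|\Om_i+\Om_j|\ge2|\e|\gamma\quad(i+j\ne0).
\end{equation}
Then there are a compact set $\Pi_*\subset\Pi$ with
$|\Pi\setminus\Pi_*|\le C\gamma^{1/6}$ and symplectic maps
$\Phi:D_{s',r/2}\to D_{s,r}$, continuous in $\xi\in\Pi_*$, such that
$K\circ\Phi=N_*+\e P_*$ is in normal form and
\begin{equation}\label{close}
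\sup\|\Phi-{\rm id}\|_{\mathbb C^{2d}\times X_1}
+\|\e^{-1}(N_*-N)+P_*-P\|_{s',r/2}\le\gamma^5 .
\end{equation}
The frequencies of $N_*$ satisfy \eqref{mel} with $|\e|\gamma$ in place of
$\gamma$.
\end{pro}

By \eqref{close}, the numbers $j\zeta_j$ change by $O(\gamma^3)$ in the norm
$|\cdot|_{\rm Lip}$, and the numbers $ijA_{ij}$ of $P$ change by $O(\gamma)$.
In particular the new tangential frequency is a bi-Lipschitz function of $\xi$
and can be used as the parameter.

\medskip
\pf We use a quadratic iteration. At step $\nu\ge0$ the domain shrinks as in
Lemma \ref{l:norm}, by $\sigma_\nu=c2^{-\nu}$ in total. Here $c$ is so small
that the limit widths exceed $s'$ and $r/2$. Let $\epsilon_\nu$ be the norm of
the current error $E$. Assume inductively that the changes made so far obey
\eqref{close}. Then \eqref{low} persists without the factor $2$. Let $\pi$ be
the projection on the removable monomials. We absorb $(1-\pi)E$ in $N$ and $P$,
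and we put $R:=\pi E$.

Discard the parameters for which
$|\om\cdot\ell+\lambda|<|\e|\gamma2^{-\nu}|\ell|^{-\tau}$ for some
$|\ell|>16L$ and $\lambda\in\Lambda$. We apply Lemma \ref{l:meas} in the form
\eqref{lines}, with $q=2$, $T=1/|\e|$ and $2L$ in place of $L$. The discarded
set has measure at most $C(\gamma2^{-\nu})^{1/6}$.

On the remaining set, $\mathcal T:=\e\,{\rm ad}_N^{-1}$ multiplies each
removable monomial by a factor whose norm $|\cdot|_{\rm Lip}$ is at most
$C(2^\nu/\gamma)^2[\ell]^{2\tau+1}$. Since ${\rm ad}_P$ raises the order,
$$
F:=\sum_{k=0}^4(-\mathcal T\pi\,{\rm ad}_P)^k\,\mathcal TR
\qquad\mbox{solves}\qquad\{N,F\}+\e\pi\{P,F\}=\e R .
$$
Thus $\{F,K\}=\e Q$ with $Q:=-R+(1-\pi)\{F,P\}+\{F,R\}$, and
$$
K\circ\Phi_F=N+\e\big(P+(1-\pi)\{F,P\}+E_+\big),\qquad
E_+:=\{F,R\}+\sum_{k\ge1}\frac{{\rm ad}_F^kQ}{(k+1)!}.
$$
We absorb $(1-\pi)\{F,P\}$ in $N$ and $P$. By Lemma \ref{l:norm} there is
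$c_1=c_1(d)$ such that, for $\gamma_0$ small, the quantities $F$, $\{F,P\}$,
$Q$ and $\Phi_F-{\rm id}$ are bounded by $(2^\nu/\gamma)^{c_1}\epsilon_\nu$,
and $\epsilon_{\nu+1}\le(2^\nu/\gamma)^{c_1}\epsilon_\nu^2$. If $M_0$ is large
in terms of $c_1$, this gives $\epsilon_\nu\le\gamma^{M_0(3/2)^\nu}$, and the
sum of all the changes is at most $\gamma^6$. The induction is closed.

By Cauchy's estimates the compositions of the maps $\Phi_F$ converge
uniformly, and the limit satisfies \eqref{close}. One more exclusion, of
measure $C\gamma^{1/6}$, gives \eqref{mel} for $N_*$.\qed

\section{High frequency asymptotics}\label{s:asy}

In this section we fix one torus of a KAM family and prove \eqref{four}. Put
$$
\cU:=\sum_j\Psi_je_j,\qquad U(\theta,x):=\cU|_{y=w=0},\qquad
V:=f'(U)=\sum V_{\ell p}e^{\ii(\ell\cdot\theta+px)},
$$
and $D:=\om\cdot\partial_\theta$, $\square:=D^2-\partial_x^2$. The function $U$
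is analytic in $\theta$ and solves $\square U+f(U)=0$. Hence $U$ and $V$ are
smooth. Moreover $V$ is even in $x$.

\subsection{The normal frequencies}

\begin{pro}\label{p:wkb}
As $j\to+\infty$ we have $\Om_j=j+m_1j^{-1}+m_3j^{-3}+O(j^{-4})$, where
\begin{equation}\label{m}
m_1=\frac12\av V,\qquad
m_3=-\frac{m_1^2}{2}-\frac18\sum_{(\ell,p)\ne0}
\frac{\om\cdot\ell+p}{\om\cdot\ell-p}\,|V_{\ell p}|^2 .
\end{equation}
\end{pro}

\pf We use a WKB expansion. The function
$e^{\ii(\tilde\Om t+jx)}\chi(\om t,x)$ solves the linearized equation if
\begin{equation}\label{wkb}
(j^2-\tilde\Om^2)\chi+2\ii(\tilde\Om D-j\partial_x)\chi+(\square+V)\chi=0 .
\end{equation}
Insert $\tilde\Om=j+\sum_{k\ge1}m_kj^{-k}$ and
$\chi=1+\sum_{k\ge1}\chi_kj^{-k}$, with $\av{\chi_k}=0$. Let
$\partial:=D-\partial_x$. At order $j^{1-k}$ we find that
$2\ii\,\partial\chi_k-2m_k$ equals a smooth function determined by the previous
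orders. By \eqref{mel} this defines $m_k$ and a smooth $\chi_k$. The first two
equations give $m_1=\av V/2$ and, with $\tilde V:=V-\av V$,
$$
2\ii\,\partial\chi_1=-\tilde V,\qquad
2\ii\,\partial\chi_2=2m_2-(\square+\tilde V)\chi_1 .
$$
The first one implies $\av{\tilde V\chi_1}=\av{\tilde V\chi_1^2}=0$. The mean
of \eqref{wkb} is $\tilde\Om^2-j^2=\av{V\chi}$. Therefore $m_2=0$ and
$$
2m_3+m_1^2=\av{\tilde V\chi_2}=\av{\chi_1\,2\ii\,\partial\chi_2}
=-\av{\chi_1\square\chi_1}.
$$
The Fourier coefficients of $\chi_1$ are $V_{\ell p}/(2(\om\cdot\ell-p))$, so
this is \eqref{m}.

It remains to compare $\tilde\Om$ with $\Om_j$. Truncate both series at $k=5$.
The odd function
$$
e^{\ii\tilde\Om t}\big(e^{\ii jx}\chi(\om t,x)-e^{-\ii jx}\chi(\om t,-x)\big)
$$
has coordinates $e^{\ii\tilde\Om t}\hat z(\om t)$, where $\hat z(\theta)$
differs from the $j$-th unit vector by $O(1/j)$ in $X$. They solve the
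linearization of \eqref{ham} up to $e^{\ii\tilde\Om t}O(j^{-4})$ in $X$. Let
$\hat w_j(\theta)$ be the $w_j$ component of
$d\Psi(\theta,0,0)^{-1}\hat z(\theta)$. Since $\Psi-w$ is bounded in $X_1$, we
have $\hat w_j=1+O(1/j)$. In the chart, the linearized equation for this
component is $\dot w_j=\ii\Om_jw_j$. Hence
$(D+\ii\tilde\Om-\ii\Om_j)\hat w_j=O(j^{-4})$. Taking the mean gives
$\Om_j=\tilde\Om+O(j^{-4})$.\qed

\subsection{The twist}

\begin{pro}\label{p:twist}
The two limits in \eqref{four} exist, and
\begin{equation}\label{b}
b_0=\tfrac14\av{f'''(U)},\qquad
b_\infty=\av{f'''(U)}+\tfrac12\av{f''(U)Y}.
\end{equation}
Here $Y(\theta,x)$ is odd in $x$ and is a weak solution of
\begin{equation}\label{Y}
(\square+V)Y=-2f''(U).
\end{equation}
Its sup norm and Lipschitz constant are bounded in terms of $S$, $s$, $r$,
$\sup\|\Psi-w\|_{X_1}$ and $\sup_i|y^{(i)}|$.
\end{pro}

\pf Put $R_j:=j(\Psi_j-w_j)$. Then $R=(R_j)$ is bounded and holomorphic with
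values in $X$. Since $\Psi$ conjugates the vector field of $N+P$ to
\eqref{ham},
\begin{equation}\label{conj}
-\ii\{N,R_j\}-jR_j-\ii\{P,R_j\}+j\delta_jw_j+\partial_{w_{-j}}P
=\tfrac14\av{f(\cU)e_{-j}}_x .
\end{equation}
For $|j|\in S$ the last two terms on the left are absent.

\step{Step 1: the Taylor coefficients of the chart.}
On a smaller domain, all the terms of \eqref{conj} except the first two are
bounded holomorphic maps into $X$. Fix $y^\alpha w_{j_1}\cdots w_{j_q}$ of
order at most $3$, and let $\Sigma:=j_1+\dots+j_q$. Let $R_{j,\ell}$ be the
coefficient of $e^{\ii\ell\cdot\theta}y^\alpha w_{j_1}\cdots w_{j_q}$ in $R_j$.
Cauchy's estimates give
$\sum_j(1+|\om\cdot\ell+\mu\cdot\Om-j|)|R_{j,\ell}|\le Ce^{-c|\ell|}$. Since
$|\om\cdot\ell+\mu\cdot\Om-\Sigma|\le C[\ell]$, we get, with a smaller $c$,
\begin{equation}\label{loc}
\sum_j[j-\Sigma]\,|R_{j,\ell}|\le Ce^{-c|\ell|},
\end{equation}
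uniformly in $j_1,\dots,j_q$. Note that $|j|\,[j-\Sigma]\ge[\Sigma]/2$. So the
coefficient of $y^\alpha w_{j_1}\cdots w_{j_q}$ in
$\cU-\sum w_je_j=\sum R_je_j/j$ is bounded in $C^1(\T^{d+1})$ and is
$O(1/[\Sigma])$ in $C^0$. The $C^1$ bound uses only the boundedness of $R$.

\step{Step 2: the left side of \eqref{conj}.}
Let $i,j\to+\infty$, with either $|i-j|\to\infty$ or $i=j$. In \eqref{conj}
substitute $y=y^{(i)}w_iw_{-i}$, take the coefficient of $w_jw_iw_{-i}$, and
average in $\theta$. Only monomials of order $3$ with $\ell=0$ and with the
charge of $w_j$ contribute. By \eqref{B}, the term $\partial_{w_{-j}}P$ gives
exactly $B_{ij}$. The first two terms give $O(\delta_j)$. Write $R_j^{(k)}$ for
the part of $R_j$ of order $k$. Then $\{P,R_j\}$ has three relevant parts.
\begin{itemize}
\item $\{P_5,R_j^{(0)}\}$ gives $O(1/j)$, by \eqref{loc}.
\item In $\{P_4,R_j^{(1)}\}$ only the integrable part of $P_4$ and the term
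$w_j$ of $R_j^{(1)}$ can produce the right charge. Their bracket carries the
factor $1/j$.
\item In $\{P_3,R_j^{(2)}\}$ a monomial $w_jw_{\pm i}w_h$ of $P_3$ must meet the
monomial $w_{-h}w_{\mp i}$ of $R_j$. If $i=j$ only the upper sign occurs. By
\eqref{norm} and \eqref{loc} the contribution is at most
$C\sup_h(|h|\,[j\pm i+h])^{-1}\le C/[j\pm i]$.
\end{itemize}
So the left side gives $B_{ij}+o(1)$.

\step{Step 3: the right side.}
After the substitution, let $Y_i$ be the coefficient of $w_iw_{-i}$ in $\cU$.
It is bounded in $C^1$. By Step 1, the coefficients of $w_j$ and $w_{\pm i}$
are $e_j+o(1)$ and $e_{\pm i}+o(1)$. The coefficients of the other
non-constant divisors of $w_jw_iw_{-i}$ are $o(1)$. Recall that
$e_je_{-j}=2-2\cos2jx$, and put $c_i:=\frac12\av{f''(U)Y_i}$. For $i\neq j$ we
obtain
$$
B_{ij}=\tfrac14\big\langle\big(f'''(U)|e_i|^2+f''(U)Y_i\big)|e_j|^2\big\rangle
+o(1)=\av{f'''(U)}+c_i+o(1).
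$$
For $i=j$, since $\av{|e_j|^4}=6$,
$$
B_{jj}=\tfrac14\big\langle\big(\tfrac12f'''(U)|e_j|^2+f''(U)Y_j\big)|e_j|^2
\big\rangle+o(1)=\tfrac34\av{f'''(U)}+c_j+o(1).
$$
Since $B$ is symmetric, $c_i-c_j\to0$ as $i,j,|i-j|\to\infty$. Hence $(c_i)$ is
a Cauchy sequence, and both limits exist. If $Y$ is a uniform limit of a
subsequence of $(Y_i)$, then \eqref{b} holds.

Finally, after the substitution the coefficient of $w_iw_{-i}$ in $\{P,\Psi\}$
vanishes. Indeed, at order $2$ the part $P_3$ produces only monomials with
$|\mu|=2$, and $\partial_yP_4$ contributes $A_{SS}y^{(i)}+iA_{Si}=0$. Taking
this coefficient in the equation of motion gives
$(\square+V)Y_i=-f''(U)(|e_i|^2+o(1))$. The weak limit is \eqref{Y}.\qed

\section{Proof of Theorem 2}\label{s:two}

In this section the KAM family is admissible.

\subsection{The choice of the new mode}

Fix a generic $\om$. Constants may depend on $\om$, but not on $n$. Let $P_3^n$
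be the part of $P_3$ which contains $w_n$ or $w_{-n}$.

\begin{lem}\label{l:cub}
For $n$ large, the equation $\{N,F\}=P_3^n$ has a solution of finite norm for
any smaller $s$. The map $\Phi_F$ changes the integrable part of $P_4$ as
follows: the entries $A_{aj}$ with $a\in S$ are unchanged, and $B$ is replaced
by a matrix $B^n$ with
$$
|B^n_{ij}-B_{ij}|\le C/|i-j|\quad(i\ne j),\qquad|B^n_{jj}-B_{jj}|\le C/j .
$$
\end{lem}

\pf Let $\Delta=\om\cdot\ell+\Om_{j_1}+\Om_{j_2}+\Om_{j_3}$ be a divisor of
$P_3^n$. Then $\ell\ne0$, because $P$ is even. By (G1),
$|\Delta|\ge|\ell|^{-\tau_3}$ except for finitely many $\ell$. For these
exceptional $\ell$, if $|\Delta|\le1$ then two of the indices have modulus at
least $n/3$. So $\Delta$ is within $C/n$ of $\om\cdot\ell+\Lambda$, and
\eqref{mel} bounds it from below. Moreover
$|j_1+j_2+j_3|\le|\Delta|+C|\ell|$. Hence in all cases
$$
|\Delta|\ge c\,[j_1+j_2+j_3]\,|\ell|^{-\tau_3-1}.
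$$
The integrable part of order $4$ changes by that of $\frac12\{F,P_3^n\}$, which
does not involve $y$. Its coefficient of $w_iw_{-i}w_jw_{-j}$ comes from
monomials $e^{\ii\ell\cdot\theta}w_jw_{\pm i}w_h$ and their conjugates, with
only the upper sign if $i=j$. By \eqref{norm} this coefficient is at most
$C\sup_h(|h|\,[j\pm i+h])^{-1}\le C/[j\pm i]$.\qed

Together with Proposition \ref{p:twist}, this gives
\begin{equation}\label{Bn}
|B^n_{ij}|\le C,\qquad \lim_{n\to\infty}B^n_{nn}=b_\infty-b_0\ne0,\qquad
\lim_{i,j,|i-j|\to\infty}B^n_{ij}=b_\infty\ \mbox{ uniformly in }n .
\end{equation}
Put $\Om_j':=B^n_{|j|\,n}/j$. This will be the derivative of $\Om_j$ with
respect to $|w_n|^2$. Let $\Lambda^n$ be defined as $\Lambda$, with the indices
$\pm n$ excluded. For an expression $\lambda=p$, $p+\Om_i$ or $\Om_i+\Om_j$, put
respectively $\lambda':=0$, $\Om_i'$ or $\Om_i'+\Om_j'$.

\begin{lem}\label{l:key}
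Let $M\in\N$. For all $n$ outside a set of density zero, every relation
\begin{equation}\label{rel}
\om\cdot\ell+k\Om_n+\lambda=0,\qquad\ell\in\Z^S,\quad k\in\Z_*,\quad
\lambda\in\Lambda^n,
\end{equation}
satisfies both $|k|>M$ and $k\Om_n'+\lambda'\ne0$.
\end{lem}

\pf Let $n$ be large, and consider a relation \eqref{rel} which violates the
conclusion. We may assume $k\ge1$. We shall show that
\begin{equation}\label{goal}
{\rm dist}(n\kappa,\Z)\le C/n
\end{equation}
for some $\kappa$ in a finite set of irrational numbers which does not depend
on $n$. By equidistribution, such $n$ have density zero.

Write $\lambda=p+\delta_i+\delta_j$ with $|i|\le|j|\le\infty$, where an infinite
index denotes an absent term. If $j$ is finite then $p=i+j$. Either $k\le M$ or
$k\Om_n'+\lambda'=0$, so \eqref{Bn} gives $k/n\le M/n+C/|i|$. Then (G2) and
\eqref{rel} give
\begin{equation}\label{size}
\frac kn+|\ell|+|kn+p|\le C\Big(\frac1n+\frac1{|i|}\Big).
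\end{equation}
By Proposition \ref{p:wkb}, the sequence $\delta_h/m_1$ is positive, strictly
decreasing and strictly convex for large $h$. We distinguish two cases,
according to a large constant $i_0$ which is fixed in the first.

\step{First case: $|i|\ge i_0$.}
By \eqref{size}, $\ell=0$ and $p=-kn$, so $k\delta_n+\delta_i+\delta_j=0$. By
monotonicity $i$ is finite and negative. If $j$ is finite it is negative too,
because $i+j<0$ and $|j|\ge|i|$. After changing the signs of $i$ and $j$,
$$
k\delta_n=\delta_i+\delta_j,\qquad i_0\le i\le j,\qquad i,j\ne n,\qquad
j=\infty\ \mbox{ or }\ i+j=kn .
$$
Monotonicity excludes $k=1$. Convexity excludes $k=2$ when $j$ is finite.
Moreover
\begin{equation}\label{harm}
\frac kn=\Big(\frac1i+\frac1j\Big)\big(1+O(i^{-2}+n^{-2})\big).
\end{equation}
It follows that $i\le3n/4$ and $j\ge3n/2$. Hence, by \eqref{Bn},
$$
k\Om_n'+\lambda'=\frac kn\big(b_\infty-b_0+o(1)\big)
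-\Big(\frac1i+\frac1j\Big)\big(b_\infty+o(1)\big)=-\frac kn\big(b_0+o(1)\big)
$$
as $i_0,n\to\infty$. We fix $i_0$ so large that this is not zero for large $n$.
Then necessarily $k\le M$, and so $i\ge n/(2M)$.

If $j=\infty$, \eqref{harm} gives $ki=n+O(1/n)$, that is $n=ki$. But then
$k\delta_n-\delta_i=m_3(k-k^3)n^{-3}+O(n^{-4})\ne0$, a contradiction. If $j$ is
finite, \eqref{harm} gives $i(kn-i)=n^2+O(1)$. So \eqref{goal} holds with
$\kappa=(k-\sqrt{k^2-4})/2$, $3\le k\le M$, which is irrational.

\step{Second case: $|i|<i_0$.}
By \eqref{size}, $\ell$ and $kn+p$ are bounded. Hence
$$
k\delta_n+\delta_j=m_1\kappa,\qquad k\le Cn,\qquad
j=\infty\ \mbox{ or }\ j=-kn+O(1),
$$
where $\kappa$ belongs to a fixed finite set. If $\kappa=0$, monotonicity
forces $k=1$ and $j=-n$, which is excluded. So $\kappa\ne0$ and
$k/n=\kappa+O(1/n)$. Thus $k$ is of order $n$, and
$$
\frac kn-\kappa=-\frac{m_3}{m_1}\,\frac k{n^3}+\frac1{|j|}+O(n^{-3}).
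$$
Since $m_1m_3<0$, we obtain $0<k-n\kappa\le C/n$. For large $n$ this is
impossible if $\kappa$ is rational. Otherwise it gives \eqref{goal}.\qed

\subsection{The excitation of the new mode}

We first write the linearized flow at a torus of a KAM family in the form
\eqref{floq}. Choose numbers $\beta_a>0$, $a\in S$, and replace $(\theta,y)$ by
the Cartesian variables
$w_{\pm a}:=\sqrt{\beta_a+y_a/a}\;e^{\pm\ii\theta_a}$. Let
$z(\theta):=\Psi(\theta,0,0)$, and let $G(\theta)$ be the differential of the
chart at this point in Cartesian variables. Then $G^{\pm1}-1$ are bounded from
$X$ to $X_1$, so $G$ is an isomorphism of $\cE$.

The linearized equations in the chart are $\dot\theta=A_{SS}y$, $\dot y=0$,
$\dot w_j=\ii\Om_jw_j$. This gives \eqref{floq} with
$\Om:={\rm diag}(\Om_j)_{j\in\Z_*}$, where $\Om_{\pm a}:=\pm\om_a$, and with
\begin{equation}\label{nil}
\cN_{aa'}=\ii\,{\rm sgn}(a)\,|a'|\,A_{|a||a'|}\,w_aw_{-a'}\big|_{y=0}
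\qquad(|a|,|a'|\in S).
\end{equation}
The other entries of $\cN$ vanish, and $\cN^2=0$.

\begin{pro}\label{p:open}
Fix a torus of an admissible family, numbers $\beta_a$ as above, $s'<s$ and
$\delta>0$. There are $n\notin S$ and an admissible family, with
$S^+=S\cup\{n\}$ and width $s'$, each of whose tori satisfies, for a suitable
$\beta_n$,
$$
\sup_{|{\rm Im}\,\theta_a|<as'}\|z^+-z\|_{X_1}
+\sup_{\theta\ {\rm real}}\big(\|G^+-G\|+\|\cN^+-\cN\|\big)
+\sup_{j\in\Z_*}|\Om_j^+-\Om_j|<\delta .
$$
The operator norms are those of $\mathcal L(X,X_1)$.
\end{pro}

\pf We restrict $\Pi$ to a small neighbourhood of the given frequency. By
continuity it is then enough to compare each new torus with the old torus from
which it is built. Put $M:=18M_0(d+1)+2$, where $M_0(d+1)$ is the exponent of
Proposition \ref{p:kam} in dimension $d+1$.

\step{Step 1: choice of $n$.}
For each generic $\om$, choose a large $n$ as in Lemma \ref{l:key}. By
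\eqref{Bn} we can require $B^n_{nn}\neq0$ and
\begin{equation}\label{schur}
\limsup_{i,j,|i-j|\to\infty}\ b_0\Big(B^n_{ij}-\frac{B^n_{in}B^n_{nj}}{B^n_{nn}}
\Big)\le-c<0 .
\end{equation}
Indeed, as $n\to\infty$ the left side tends to
$-b_0^2\,b_\infty/(b_\infty-b_0)$, which is negative by \eqref{adm}. We also
have, with $\tau':=\tau_{M+2}$,
\begin{equation}\label{dio}
|\om\cdot\ell+k\Om_n+\lambda|\ge c[\ell]^{-\tau'}\qquad
(|k|\le M,\ (\ell,k)\ne0,\ \lambda\in\Lambda^n).
\end{equation}
For large $\ell$ this is (G1). For each of the finitely many other $\ell$ it
follows from Lemma \ref{l:key} and \eqref{mel}, because $\Lambda^n$ is closed.

By countable additivity, one $n$ and one $c$ work on a compact set
$\Pi'\subset\Pi$ of positive measure. We can also arrange that $|m_1|$, $|m_3|$,
$|b_0|$, $|B^n_{nn}|$ and $|\det A_{SS}|$ are at least $c$ on $\Pi'$. From now on
$n$ is fixed, and constants may depend on it.

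\step{Step 2: Birkhoff normal form.}
At the orders $3,\dots,M$ in turn, we eliminate the non-integrable monomials
with $\sum_{j\ne n}|\mu_j|\le2$. Their divisors are controlled by \eqref{dio}
and by the second condition in \eqref{mel}. So each generating function has
finite norm after an arbitrarily small loss in $s$. This norm is $O(r^3)$, and
Lemma \ref{l:norm} applies once $r$ is reduced.

The first generating function is that of Lemma \ref{l:cub}, and the others do
not change the integrable part of order $4$. Those of orders $3$ and $4$ do not
involve $y$. Hence all of them have degree at least $3$ in $(y,w)$, and the
resulting map is tangent to the identity along $\{y=w=0\}$.

\step{Step 3: the new action-angle variables.}
For $\rho$ small and $\beta\in[\rho^2,2\rho^2]$, substitute
$$
w_{\pm n}=\sqrt{\beta+y_n/n}\;e^{\pm\ii\theta_n},\qquad
(y_a)_{a\in S}\mapsto(y_a)_{a\in S}+\beta y^{(n)} .
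$$
Take $r:=\rho/2$ and $\gamma:=\rho^{18}$. The terms of order $q\ge3$ become a
Hamiltonian of norm at most $(C\rho)^q\rho^{-2}$, including the Lipschitz
constant in $(\om,\beta)$. Let $E$ come from the orders $q>M$. Then
$\|E\|=O(\rho^{M-1})=O(\rho\,\gamma^{M_0(d+1)})$.

The other monomials either remain integrable or have charge of size at least
$3$. So they form a normal form $N^++P^+$, with $\|P^+\|=O(\rho)$. By \eqref{B}
its frequencies are
\begin{equation}\label{freq}
\om^+=(\om,\ \Om_n+\beta\Om_n')+O(\beta^2),\qquad
\Om_j^+=\Om_j+\beta\Om_j'+O(\beta^2/|j|).
\end{equation}
The remainders are polynomials in $\beta$, divisible by $\beta^2$, whose
coefficients are respectively $O(1)$ and $O(1/|j|)$ in $|\cdot|_{\rm Lip}$.
Since $|\Om_n'|\ge c/n$, the map $(\om,\beta)\mapsto\om^+$ is bi-Lipschitz,
uniformly for small $\rho$. Take $\xi_a:=\om^+_a-a$ as parameters, and $\e=1$.
Then all the hypotheses of Proposition \ref{p:kam} except \eqref{low} hold, with
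$L$ independent of $\rho$.

\step{Step 4: condition \eqref{low}.}
Write the new Fourier index as $(\ell,k)$. The conditions with $k=0$, and those
on $\Om_i^++\Om_j^+$, follow from \eqref{mel} for the old family and from
\eqref{freq}. Now fix $\om\in\Pi'$ and $(\ell,k)$ with $k\ne0$ and
$|(\ell,k)|\le16L$. Choose a large $i_1$.

Suppose that all the indices in $\lambda$ have modulus at least $i_1$. Then the
$\beta$-derivative of the divisor is $k\Om_n'+O(1/i_1+\beta)$. By Lemma
\ref{l:meas}, these divisors exclude a set of $\beta$ of measure
$O(\gamma^{1/6})=O(\rho^3)$.

Only finitely many of the other divisors have modulus at most $1$ at
$\beta=0$. By Lemma \ref{l:key}, each of them has a non-zero value or a non-zero
derivative there. So for small $\rho$ they all have modulus at least
$c(\om)\rho^2>2\gamma$.

By Fatou's lemma, \eqref{low} holds on a compact subset of
$\Pi'\times[\rho^2,2\rho^2]$ of measure at least $|\Pi'|\rho^2/2$. Proposition
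\ref{p:kam} removes a further set of measure $O(\rho^3)$. A set of positive
measure remains, and we parametrize it by the final tangential frequency.

\step{Step 5: closeness.}
All the limits below are for $\rho\to0$ and are uniform in the parameters. Put
$\beta_n:=\beta$. In Cartesian variables the new chart is the old one composed
with three maps: that of Step 2, the translation by $\beta y^{(n)}$, and the map
$\Phi$ of \eqref{close}. At the new torus, each of them tends to the identity
together with its differential. For $\Phi$ this follows from Cauchy's
estimates, since $\gamma^5=\rho^{90}$. Hence $z^+\to z$ and $G^+\to G$.

The numbers $ijA^+_{ij}$ differ by $O(\rho^2)$ from those obtained in Step 2.
So \eqref{nil} gives $\cN^+\to\cN$. By \eqref{freq} and \eqref{close},
$\Om^+\to\Om$.

A finite generating set in the spectrum of $z$ stays in the spectrum of $z^+$.
The coefficient of $e^{\ii\theta_n}$ in $z^+_n$ is
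$\sqrt\beta\,(1+O(1/n))+O(\beta)$, where the first constant depends only on the
old family. It is not zero if $n$ was chosen large. By \eqref{inj}, $z^+$ is
injective.

\step{Step 6: admissibility.}
Since $B^n_{nn}\ne0$, the block $A^+_{S^+S^+}$ is invertible, and we have a KAM
family. By the quotient formula for Schur complements,
$B^+_{ij}=B^n_{ij}-B^n_{in}B^n_{nj}/B^n_{nn}+O(\rho^2)$, uniformly in $i,j$.
Since $U^+\to U$, we have $b_0^+\to b_0$ and $m_1^+\to m_1$. Thus \eqref{schur}
gives $b_0^+b_\infty^+<0$.

It remains to prove that $m_3^+\to m_3$. Consider the series \eqref{m} for the
new torus. Its multipliers are at most $C\gamma^{-1}[(\ell,k)]^{\tau+1}$, and
$\sum_p|V^+_{\ell kp}|^2$ decays exponentially in $(\ell,k)$, uniformly in
$\rho$. So the terms with $|\ell|>\log^2\rho$ contribute $o(1)$.

Up to $O(\gamma^5)$, $V^+$ is the restriction to
$w_{\pm n}=\sqrt\beta e^{\pm\ii\theta_n}$ of a function which is holomorphic and
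bounded on a fixed domain. So its harmonics with $|k|>M$ have size
$O(\rho^M+\gamma^5)=O(\gamma)$ in an analytic norm, and they contribute
$O(\gamma)$.

In the remaining terms the divisors are at least $c[\ell]^{-\tau'}/2$ in
modulus, by \eqref{dio}, \eqref{freq} and \eqref{close}. Hence their sum tends
to the series for the old torus. We conclude that $m_1^+m_3^+<0$ for small
$\rho$.\qed

\subsection{Passage to the limit}

\noindent\textsc{Proof of Theorem 2 completed.}
We apply Proposition \ref{p:open} repeatedly, each time to one torus of the
family just constructed. We keep the widths above $s/2$. We choose the errors
so rapidly decreasing that their sum is less than $\delta$, and that the
following properties of the $\nu$-th torus survive in the limit:
\begin{itemize}
\item $G$ is invertible;
\item $\om\cdot\ell\ne0$ for $0<|\ell|\le\nu$;
\item the Fourier coefficients of $z$ do not vanish on a finite generating set.
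\end{itemize}
Let $S$ be the union of the sets of excited modes. Then $z,G,G^{-1},\cN$
converge uniformly on $\T^S$, and $\Om$ converges as well. The limit
frequencies are rationally independent. Passing to the limit in Duhamel's
formula for \eqref{ham} and for its linearization, we find that
$z(\theta+\om t)$ is a solution and that \eqref{floq} holds. By \eqref{inj}, $z$
is injective.

Since $|\om_a|\le Ca$, the convergence is uniform for $t$ in a complex strip.
So $u$ is analytic in $t$, and by $u_{xx}=u_{tt}+f(u)$ so is $u_x$. Regard $x$ as
the evolution variable. The Cauchy-Kovalevskaya theorem and local uniqueness
for the wave equation show that $u$ is analytic in $(t,x)$.

Finally, a KAM family has uncountably many frequency modules, so it contains
two different tori. At each step we can continue from either of them, with all
later errors much smaller than their Hausdorff distance. This produces a
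continuum of different limits.\qed

\section{Proof of Theorem 1}\label{s:one}

We have to find admissible families with $S=\{1\}$.

\subsection{The resonant system}\label{ss:res}

Let $\e$ be small, with the sign of $a_3$. The rescaling
$u\to\sqrt{2\e/a_3}\,u$ turns the nonlinearity into $f=2\e u^3+O(\e^2)$. We use
the norm \eqref{norm} with $S=\emptyset$ and a fixed large $r$. In this norm
$\|\av{u^k}_x\|\le(2r)^k$, so $H=H_2+\frac\e8\av{u^4}_x+O(\e^2)$.

The quartic monomials with $j_1+\dots+j_4\ne0$ have non-zero integer divisors.
By Lemma \ref{l:norm}, a map which is $O(\e)$-close to the identity eliminates
them. Identify $z$ with the function $\sum z_je^{\ii j\varphi}$ on $\T$. The new
Hamiltonian is
\begin{equation}\label{avg}
H_2+\e Z+O(\e^2),\qquad H_2=\tfrac12\av{z'^2},\qquad
Z=\tfrac14\av{z^4}+\tfrac34\av{z^2}^2 .
\end{equation}

For $0<q<1$ let $\vartheta_2:=\sum_{k\in\Z}q^{(k+1/2)^2}$ and
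$\vartheta_3:=\sum_{k\in\Z}q^{k^2}$. Let cn be the Jacobi function of modulus
$\vartheta_2^2/\vartheta_3^2$. By its differential equation and its Fourier
series [WW27, Ch.~XXII], the function
$$
\eta(\varphi):=\sqrt2\,\vartheta_2^2\,{\rm cn}(\vartheta_3^2\varphi)
=\sum_{j\ {\rm odd}}\eta_je^{\ii j\varphi},\qquad
\eta_j=\frac{2\sqrt2}{q^{j/2}+q^{-j/2}},
$$
solves
\begin{equation}\label{duff}
\eta''+g\eta+\eta^3=0,\qquad
g(q):=\vartheta_3^4-2\vartheta_2^4=1-24q+24q^2-96q^3+\dots
\end{equation}
Put $\sigma(q):=\av{\eta^2}=16\sum_{j>0\ {\rm odd}}q^j(1+q^j)^{-2}$.
Differentiating the two series we find
\begin{equation}\label{der}
-24\le g'\le-23,\qquad15\le\sigma'\le16\qquad\mbox{for }0<q\le0.015 .
\end{equation}
So $g=3\sigma$ at exactly one $q\in[1/72,1/68]$. We fix this $q$, and then
$0.647\le g\le0.681$. Equation \eqref{duff} now says that $dZ=\xi\,dH_2$ at the
point $\sqrt\xi\,\eta$, for every $\xi>0$. We put
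$W:=3\eta^2+3\sigma=\sum W_ke^{\ii k\varphi}$.

For $\xi\in[1,2]$ we introduce symplectic variables $(\theta,\tilde y,v)$ by
$$
z_{\pm1}=\sqrt I\,e^{\pm\ii\theta},\qquad
z_j=e^{\ii j\theta}(\sqrt\xi\,\eta_j+v_j)\quad(|j|\ge2),\qquad
\tilde y=H_2(z)-\xi H_2(\eta).
$$
The last equation determines $I$. Since $Z$ is translation invariant, it does
not depend on $\theta$. Up to a constant and to terms of order at least $3$, it
equals $\xi\tilde y+\xi Z_2(v)$, where
\begin{equation}\label{hess}
\begin{gathered}
2Z_2(v)=\av{Wh^2}+6\av{\eta h}^2-\av{h'^2},\\
h:=\sum_{|j|\ge2}v_j\big(e^{\ii j\varphi}-2t_j\cos\varphi\big),\qquad
t_j:=\frac{j^2\eta_j}{2\eta_1}.
\end{gathered}
\end{equation}
This is the Hessian of $Z-H_2$ on the tangent space to the level set of $H_2$.
Let $J:={\rm diag}(j)_{|j|\ge2}$.

\begin{lem}\label{l:spec}
There is an invertible symplectic change $v=\sM\tilde v$ such that
$Z_2=-\sum_{j\ge2}\nu_j\,j\tilde v_j\tilde v_{-j}$. The numbers
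$\nu_j=-\nu_{-j}$ are real, and
$$
|j-\nu_j|\le\min(0.96,\ C/|j|),\qquad|\nu_i-\nu_j|\ge0.4\quad(i\ne j).
$$
The matrix $\sM$ is real, its entries vanish when $i-j$ is odd, and
$$
\sM_{-i,-j}=\sM_{ij},\qquad\sM^TJ\sM=J,\qquad
|(\sM-1)_{ij}|\le Ce^{-c|i-j|}/|i| .
$$
\end{lem}
\pf See the Appendix.\qed

\subsection{The family of periodic solutions}

We leave the rotating frame by the symplectic change
$\tilde v_j=e^{-\ii j\theta}w_j$, $\tilde y=y+\sum_{j\ge2}jI_j$. Then
\begin{align*}
z_j&=\sqrt\xi\,\eta_je^{\ii j\theta}+\sum_ke^{\ii(j-k)\theta}\sM_{jk}w_k
\qquad(|j|\ge2),\\
I&=\xi\eta_1^2+y-\sqrt\xi\sum_{|j|\ge2}j^2\eta_jv_j
+\frac12\sum_{i,j}(J^2-\sM^TJ^2\sM)_{ij}\,\tilde v_{-i}\tilde v_j .
\end{align*}
The matrix $J^2-\sM^TJ^2\sM=\sM^TJ(\sM J-J\sM)$ has entries $O(e^{-c|i-j|})$,
with a smaller $c$. Hence $I$ and $\sqrt I$ have finite norm for small $s$ and
$r$, and $z-w$ is bounded in $X_1$.

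Substituting a single diagonal of $\sM$ in one argument of a multilinear form
multiplies its norm at most by the supremum of the entries of that diagonal.
Summing over the diagonals, we see that $Z$ has finite norm in the new
variables, and that the remainder in \eqref{avg} is still $O(\e^2)$. Both are
even, because $(\theta,w)\mapsto(\theta+\pi,-w)$ corresponds to $z\mapsto-z$.
Moreover
$$
H_2=y+\sum_{j\ge2}jI_j,\qquad
Z=\xi y+\xi\sum_{j\ge2}(j-\nu_j)I_j+(\mbox{order}\ge3).
$$

All the monomials of $Z$ satisfy $\ell+j_1+\dots+j_q=0$. So the divisor of a
removable one, with respect to the quadratic part of $Z$, is
$-\xi\,\mu\cdot\nu$ with $0<|\mu|\le2$. By Lemma \ref{l:spec} it is bounded away
from zero. Two Birkhoff steps, which preserve $H_2$, put $Z$ in normal form.

Its twist $A_{11}$ is not zero. Indeed, along the curve
$k\mapsto k\sqrt\xi\,\eta$ we have $dZ=k^2\xi\,dH_2$, hence
$\partial_yZ=k^2\xi$. On the other hand
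$\partial_yZ=\xi+A_{11}y+O(y^2+\|w\|_X^2)$, and $(y,w)=O(k-1)$ on this curve.

We now apply Proposition \ref{p:kam} on $\Pi=[1,2]$, with
$\zeta_j=\xi(j-\nu_j)$ for $j\geq 2$, $\|E\|=O(\e)$ and
$\gamma:=|\e|^{1/(2M_0)}$. Let us check \eqref{low}. Each divisor there is an
integer plus $O(\e)$. If the integer vanishes, then $\ell\ne0$ and the divisor
is one of
$$
\e\xi\ell,\qquad\e\xi(\ell+i-\nu_i),\qquad
-\e\xi(\nu_i+\nu_j)\ \mbox{ with }\ i+j=-\ell .
$$
By Lemma \ref{l:spec} its modulus is at least $0.04|\e|$.

For every small $\e$ we obtain a KAM family with $S=\{1\}$. Its frequencies are
$\om=1+\e(\xi+o(1))$, and they fill the interval between $1+\e$ and $1+2\e$ up
to a set of measure $o(|\e|)$. Uniformly for $\theta$ in a complex strip,
\begin{equation}\label{U}
U=\sqrt\xi\,(\eta_+-\eta_-)+o(1),\qquad\eta_\pm:=\eta(\theta\pm x).
\end{equation}
Since $\eta_1\ne0$, the charts are injective on the torus, by \eqref{inj}.

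\subsection{The sign conditions}

\step{The frequencies.}
By \eqref{U}, $V=6\e\xi\big((\eta_+-\eta_-)^2+o(1)\big)$. Hence
$m_1=\e(6\xi\sigma+o(1))$. In the series \eqref{m}, the terms with $p\ne\ell$
contribute $O(\e^2)$. Indeed, either $|\om\ell-p|\ge1/2$, or
$|\ell|\ge c/|\e|$. In the second case the coefficients are exponentially
small, while $|\om\ell-p|\ge|\e|\gamma|\ell|^{-\tau}$. The terms with $p=\ell$
have the multiplier $(\om+1)/(\om-1)$, and to leading order they come from
$\eta_+^2$. Therefore
$$
m_3=-9\e\xi\big(\av{\eta^4}-\av{\eta^2}^2+o(1)\big),
$$
and $m_1m_3<0$ for small $\e$.

\step{The twist.}
By \eqref{b}, $b_0=3\e+O(\e^2)$. The functions $Y$ of Proposition
\ref{p:twist} are bounded and Lipschitz uniformly in $\e$, because the factor
$\e$ cancels in $y^{(i)}$. Take any sequence of tori with $\e\to0$. Along a
subsequence, $\xi$ and $Y$ converge. By \eqref{Y} the limit of $Y$ solves the
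free wave equation, and it is odd in $x$. So we can write it as
$\xi^{-1/2}(h_+-h_-)$, with $\av h=0$.

Test \eqref{Y} against $\phi_+-\phi_-$, where $\phi$ is smooth and $\av\phi=0$.
Dividing by $4\e\sqrt\xi$ and passing to the limit, we get
$$
\big\langle h\,\big(\phi''+W\phi+6\av{\eta\phi}\eta\big)\big\rangle
=-12\av{\eta\phi}.
$$
Choose $\phi=\partial_q\eta$. By \eqref{duff}, $\phi''+W\phi=-g'\eta$, and
$\av{\eta\phi}=\sigma'/2$. Hence $(3\sigma'-g')\av{h\eta}=-6\sigma'$. Then
\eqref{b} and \eqref{der} give
$$
\frac{b_\infty}{\e}\longrightarrow12\big(1+\av{h\eta}\big)
=-12\,\frac{3\sigma'+g'}{3\sigma'-g'}<0 .
$$
The limit does not depend on the subsequence. So $b_0b_\infty<0$ on the whole
family for small $\e$.

\medskip\noindent\textsc{Proof of Theorem 1 completed.}
Let $\mathcal C$ be the union of the sets of frequencies of these admissible
families, for $|\e|=2^{-k}$ with $k$ large. It has one-sided density one at
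$1$. Undoing the rescaling in \eqref{U} gives the formula for $u_\om$. The proof
of Theorem 2 applies to every torus of these families, and it gives the
infinite dimensional tori.\qed

\section{Appendix}

\noindent\textsc{Proof of Lemma \ref{l:norm}.}
For a tensor $F$, not necessarily symmetric, let $|F|$ be the supremum of the
sums of the moduli of its entries over any one index, the others being fixed.
Every entry is at most $|F|$ in modulus, and symmetrization does not increase
$|F|$. A tensor product has norm at most $|F||K|$. The same holds for a
contraction over one index, because
$$
\sum_{j_1}\sum_j|F_{-j,j_1,\dots}||K_{j,\dots}|
\le|F|\sum_j|K_{j,\dots}|\le|F||K| .
$$
In particular \eqref{norm} is submultiplicative.

Call a {\sl block} the part of a series with given $(\ell,\alpha,q)$, and call
$n:=\sum a|\ell_a|+2|\alpha|+q$ its size. For two blocks, the bounds above give
$\|\{F,K\}\|_{s,r}\le r^{-2}n_Fn_K\|F\|_{s,r}\|K\|_{s,r}$, and the bracket
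consists of blocks of size at most $n_F+n_K$.

Now take $k$ blocks of $F$, of sizes $n_1,\dots,n_k$, and one block of $K$. Let
$n$ be the sum of the $k+1$ sizes. In the norm $\|\cdot\|_{s',r'}$, their
iterated bracket is bounded by the product of their norms $\|\cdot\|_{s,r}$
times
$$
(r')^{-2k}\,n_1\cdots n_k\;n^ke^{-\sigma n}\le k!\,C^k(r\sigma)^{-2k}.
$$
Summing over the blocks gives the first claim. Lipschitz constants are
estimated by multilinearity.

Finally, a form $F$ of degree $q$ in $w$ satisfies
$\sum_j|\partial_{w_j}F|\le q|F|\,\|w\|_X^{q-1}$. Hence, on
$D_{s-\sigma/2,\,re^{-\sigma/2}}$, the vector field of $F$ satisfies
$|\dot\theta_a|\le C\epsilon\sigma$, $|\dot y_a|\le C\epsilon\sigma r^2$ and
$\|\dot w\|_{X_1}\le C\epsilon\sigma r$. The claim on $\Phi_F$ follows.\qed

\noindent\textsc{Proof of Lemma \ref{l:meas}.}
We may assume $t\le1$. A single function $\phi$ comes within $t$ of at most
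$4\kappa L+3$ points of $T\Z$, and each of them accounts for measure at most
$2t/\kappa$. So a single $\phi$ accounts for measure at most $14Lt$. This
settles $q=0$.

Let $\mathfrak m_q(t)$ be the measure to be estimated, and put
$k_0:=t^{-1/(q+1)}$. At most $Ck_0^q$ functions $\phi$ have all their indices
bounded by $k_0$. In any other $\phi$ we drop one term of modulus at most
$L/k_0$. Thus $\mathfrak m_q(t)\le Ck_0^qt+\mathfrak m_{q-1}(t+L/k_0)$, and the
result follows by induction.\qed

\noindent\textsc{Proof of Lemma \ref{l:spec}.}
Expanding \eqref{hess} we get
$2Z_2=\sum_j(W_0-j^2)v_jv_{-j}+\sum_{i,j}Q_{ij}v_{-i}v_j$, where
$Q_{ij}=W_{i-j}\mathbf 1_{i\ne j}+Q'_{ij}$ and
$$
Q'_{ij}=6(1-i^2)(1-j^2)\eta_i\eta_j-t_ip_j-p_it_j+2(W_0-1+W_2)t_it_j,\qquad
p_j:=W_{j-1}+W_{j+1}.
$$
The matrix $Q$ is real and symmetric, $Q_{-i,-j}=Q_{ij}$, and
$|Q_{ij}|\le Ce^{-|i-j|}$. It couples only indices of the same parity, and $Q'$
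involves only odd indices. The equation of motion of $Z_2$ is
$\dot v=-\ii\mathcal Av$, with
$$
\mathcal A:={\rm diag}(d_j)-T,\qquad d_j:=j-W_0/j,\qquad T:=J^{-1}Q .
$$

\step{Size of $T$.}
We have $W_0=2g\in[1.29,1.37]$ and $\eta_1^2\le\sigma/2\le0.114$. Since
$q\le1/68$, we have $\eta_{2k+1}\le66^{-k}\eta_1$. All the $W_k$ are
non-negative, $W_2\ge3\eta_1^2$, and
$$
\sum_{k\ne0}W_k=3\big(\eta(0)^2-\sigma\big)
\le3\eta_1^2\big(4(66/65)^2-2\big)\le6.373\,\eta_1^2 .
$$
Hence $\sum_{k\ge2}W_k\le0.37$ and $\sum_{|k|\ge4}W_k\le0.043$. For $|j|\ge2$
these bounds give
$$
\sup t_j\le0.07,\qquad\sum t_j\le0.15,\qquad
\sup p_j\le0.37,\qquad\sum p_j\le0.78,
$$
and $|Q'_{ij}|\le4.3\,t_it_j+t_ip_j+p_it_j$. So $\sum_i|Q'_{ij}|\le0.16$ and
$|Q_{ij}|\le0.53$. The column sums of $|T|$ are at most
$$
0.37\Big(\frac12+\frac16\Big)+\frac{0.043}2\quad(j\mbox{ even}),\qquad
0.37\Big(\frac13+\frac17\Big)+\frac{0.043+0.16}3\quad(j\mbox{ odd}).
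$$
Therefore $\|T\|_{\mathcal L(X)}\le0.27$.

\step{Eigenvalues.}
The numbers $d_j$ are at distance at least $1$ from each other. Consider the
Riesz projections of ${\rm diag}(d_j)-\kappa T$, $0\le\kappa\le1$, on the
circles $|\nu-d_j|=1/2$. They show that $\mathcal A$ has exactly one eigenvalue
$\nu_j$ with $|\nu_j-d_j|\le0.27$, and that it is simple. By the symmetries of
$\mathcal A$, it is real and $\nu_{-j}=-\nu_j$. Thus
$|j-\nu_j|\le W_0/2+0.27\le0.96$ and $|\nu_i-\nu_j|\ge0.46$.

\step{Eigenvectors.}
A real eigenvector $x$ for $\nu_j$ satisfies $(d_i-\nu_j)x_i=(Tx)_i$, where
$|d_i-\nu_j|\ge0.73$ for $i\ne j$. So
$\sum_{i\ne j}|x_i|\le0.37\|x\|_X$. We can therefore normalize $x_j=1$, and then
$\|x\|_X\le1.6$. The $j$-th equation gives $|\nu_j-d_j|\le C/|j|$.

The other equations determine $x$ as the fixed point of a contraction. For
small $c$ this is also a contraction with the weight $e^{c|i-j|}$, uniformly in
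$j$. Hence $|x_i|\le Ce^{-c|i-j|}$, and the equations improve this to
$|x_i|\le Ce^{-c|i-j|}/|i|$ for $i\ne j$. Moreover
$$
\sum_{i\ne j}|i|\,x_i^2\le\frac{0.53\cdot1.6}{0.73}\cdot0.6<1 .
$$
So we can multiply $x$ by a positive factor $1+O(1/|j|)$ to obtain
$\sum_i i\,x_i^2=j$.

Let $\sM$ have these eigenvectors as its columns. Since $J\mathcal A$ is
symmetric and the eigenvalues are distinct, $\sM^TJ\sM=J$. The symmetries of
$Q$ give $\sM_{-i,-j}=\sM_{ij}$ and the parity property. So $\sM$ is symplectic
and preserves the reality condition. It is injective and $\sM-1$ is compact on
$X$, so it is invertible. Finally
$Z_2=-\frac12\sum_jjv_{-j}(\mathcal Av)_j
=-\sum_{j\ge2}\nu_j\,j\tilde v_j\tilde v_{-j}$.\qed

\section*{References}
\footnotesize
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

[BP01] Bambusi, D.; Paleari, S.: {\sl Families of periodic solutions of
resonant PDEs}, J. Nonlinear Sci. 11 (2001), 69--87.

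[BGR24] Bernier, J.; Gr\'ebert, B.; Robert, T.: {\sl Infinite dimensional
invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

[BPr26] Bernier, J.; Procesi, M.: {\sl Lagrangian invariant tori for completely
resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

[BBi06] Berti, M.; Biasco, L.: {\sl Forced vibrations of wave equations with
non-monotone nonlinearities}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 23
(2006), 439--474.

[BBP13] Berti, M.; Biasco, L.; Procesi, M.: {\sl KAM theory for the Hamiltonian
derivative wave equation}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 301--373.

[BBo06] Berti, M.; Bolle, P.: {\sl Cantor families of periodic solutions for
completely resonant nonlinear wave equations}, Duke Math. J. 134 (2006),
359--419.

[Bo96] Bourgain, J.: {\sl Construction of approximative and almost periodic
solutions of perturbed linear Schr\"odinger and wave equations}, Geom. Funct.
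Anal. 6 (1996), 201--230.

[CY21] Cong, H.; Yuan, X.: {\sl The existence of full dimensional invariant
tori for 1-dimensional nonlinear wave equation}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 38 (2021), 759--786.

[GMP05] Gentile, G.; Mastropietro, V.; Procesi, M.: {\sl Periodic solutions for
completely resonant nonlinear wave equations with Dirichlet boundary
conditions}, Comm. Math. Phys. 256 (2005), 437--490.

[H26] Huang, G.: {\sl Infinite-dimensional invariant tori for generalized
Benjamin-Ono equations on the circle}, arXiv:2612.03140.

[K87] Kuksin, S. B.: {\sl Hamiltonian perturbations of infinite-dimensional
linear systems with an imaginary spectrum}, Funct. Anal. Appl. 21 (1987),
192--205.

[LS88] Lidskii, B. V.; Shulman, E. I.: {\sl Periodic solutions of the equation
$u_{tt}-u_{xx}+u^3=0$}, Funct. Anal. Appl. 22 (1988), 332--333.

[P96] P\"oschel, J.: {\sl Quasi-periodic solutions for a nonlinear wave
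equation}, Comment. Math. Helv. 71 (1996), 269--296.

[P02] P\"oschel, J.: {\sl On the construction of almost periodic solutions for
a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002),
1537--1549.

[Pr05] Procesi, M.: {\sl Quasi-periodic solutions for completely resonant
nonlinear wave equations in 1D and 2D}, Discrete Contin. Dyn. Syst. 13 (2005),
541--552.

[R67] Rabinowitz, P.: {\sl Periodic solutions of nonlinear hyperbolic partial
differential equations}, Comm. Pure Appl. Math. 20 (1967), 145--205.

[W90] Wayne, C. E.: {\sl Periodic and quasi-periodic solutions of nonlinear
wave equations via KAM theory}, Comm. Math. Phys. 127 (1990), 479--528.

[WW27] Whittaker, E. T.; Watson, G. N.: {\sl A Course of Modern Analysis},
4th ed., Cambridge University Press, 1927.

[WY26] Wu, Y.; Yuan, X.: {\sl Infinite-dimensional invariant tori for the
perturbed modified KdV equation}, arXiv:2611.24652.

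[Y06] Yuan, X.: {\sl Quasi-periodic solutions of completely resonant nonlinear
wave equations}, J. Differential Equations 230 (2006), 213--274.

\end{document}
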